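# Dynamical mean-field theory is exact in infinite dimensions at every coupling and positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive dynamical mean-field theory (DMFT) from the Hubbard model on $\mathbb Z^d$ with hopping $(2d)^{-1/2}$, as $d\to\infty$. The on-site interaction is arbitrary. At every positive temperature, every limit of symmetric equilibrium states is a mixture of products of Anderson impurity states that solve the DMFT equations. At high temperature, and at weak coupling, the solution is unique. For product initial states, the real-time dynamics converges to nonequilibrium DMFT for all times. The proofs rest on an operator version of the overlapping-loop estimate of Feldman, Knörrer and Trubowitz.

## 1. Introduction

DMFT is founded on the assertion that, as $d\to\infty$, the self-energy of lattice fermions becomes local and is that of one site coupled to a self-consistent free bath.

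**Previous results.** Metzner and Vollhardt [2] and Müller-Hartmann [3] found the scaling and showed locality order by order in perturbation theory. Brandt and Mielsch [4] obtained the equations for the Falicov–Kimball model. Georges and Kotliar, and Jarrell [5], obtained them for the Hubbard model. The diagrammatic, cavity and loop derivations [6–8] take $d\to\infty$ term by term, without controlling the remainder.

Mathematical work on fermionic DMFT concerns the equations themselves: see Lindsey [9], and the existence theorem of Cancès, Kirsch and Perrin-Roussel [10] for an approximate impurity solver. Farhat, Périce and Petrat [11] proved large-$d$ limits for bosons with hopping $1/d$, where the mean field is a number and there is no bath. For the disordered all-to-all SYK model, the Schwinger–Dyson free energy was recently derived at all temperatures [12]. I know of no nonperturbative derivation of DMFT from the Hubbard model in any interacting regime.

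**What is new.** Theorems 1–3 give such a derivation. Theorems 1 and 3 have no smallness assumption. I do not determine which DMFT solutions are selected when there are several, and I do not treat ground states.

**Method.** Feldman, Knörrer and Trubowitz [1, Definition VI.1] gain a small factor whenever three lines join two vertices, so that two loops overlap. They show that it suffices to expose one such triple contraction while the rest of the expansion stays resummed. The unimproved terms form an explicit family, the ladders.

We follow this strategy with small factor $d^{-1/2}$. Our lines are anticommutators of interacting Heisenberg fields, controlled by Lieb–Robinson bounds for multiple commutators [13]. This removes the restriction to weak coupling. The unimproved terms are self-avoiding chains. The KMS condition then forces the bath to be Gaussian, after a central decomposition as in static mean-field theory [14].

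## 2. Model and results

### The lattice

Fix an even $N$. Each $x\in\mathbb Z^d$ carries a column $\gamma_x$ of $N$ self-adjoint operators, with $\{\gamma_x^a,\gamma_y^b\}=\delta_{xy}\delta^{ab}$. For columns $X,Y$, the symbol $\{X,Y\}$ denotes the matrix with entries $\{X^a,Y^b\}$. Let $h=h_d$ be $(2d)^{-1/2}$ times the adjacency matrix, and set
$$H=\frac i2\sum_{x,y}h_{xy}\,\gamma_x\cdot J\gamma_y+\sum_xV(\gamma_x).$$
Here $J$ is real and antisymmetric with $\|J\|\le1$, and $V$ is any even self-adjoint polynomial. Write $\alpha_t$ for the Heisenberg dynamics, $\gamma_x(t)=\alpha_t(\gamma_x)$, and $F=i[V,\gamma]$.

The Hubbard model has $N=4$ and $c_s=(\gamma^{2s-1}+i\gamma^{2s})/\sqrt2$ for $s=1,2$. It has $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ for each spin and $V=Un_1n_2-\mu(n_1+n_2)$.

### Standard facts

Fix $0<\beta<\infty$. KMS means $\beta$-KMS. We use four known results.

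- **F1** [15]. Consider the Clifford C\*-algebra of a real Hilbert space, with the dynamics induced by a strongly continuous orthogonal group. It has exactly one even KMS state, and this state obeys Wick's rule.
- **F2** [16; 17, §5.4.1]. Perturbing a dynamics by a self-adjoint element $W$ gives a bijection between KMS states, which preserves evenness if $W$ is even. The perturbed imaginary-time correlations are given by the normalized, convergent Dyson series in $W$.
- **F3** [16]. Ordered imaginary-time correlations of a KMS state extend analytically to complex times with real parts ordered in $[0,\beta]$. They are continuous up to the boundary and bounded by the product of the operator norms.
- **F4** [17, Theorem 5.3.30]. On a separable unital C\*-algebra, each KMS state is the barycentre of a unique probability measure on factor KMS states.

### The DMFT equations

A *bath* is a continuous positive-definite function $D:\mathbb R\to\mathbb R^{N\times N}$ with $\|D(0)\|\le1$. Its *impurity model* is generated by one column $\gamma$ and self-adjoint fields $\xi(t)$ with
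$$\{\xi(t),\xi(s)\}=D(t-s),\qquad\{\gamma,\xi(t)\}=0.$$
Its dynamics is the group that fixes $\gamma$ and shifts $\xi$, perturbed by $V+i\gamma\cdot\xi(0)$. By F1 and F2 it has a unique even KMS state $\varphi_D$.

Put $g(t)=\varphi_D(\{\gamma(t),\gamma\})$, and write $\hat f(p)=\int_0^\infty e^{-pt}f(t)\,dt$ for $\operatorname{Re}p>0$. The self-energy $\sigma$ is defined by
$$\hat g=(p+\hat D+\sigma)^{-1}.$$
By Lemma 6, $\sigma(p)$ is bounded uniformly in $D$ and has nonnegative Hermitian part. In the usual notation, $z=ip$, $G=-i\hat g$, $\Delta=-i\hat D$ and $\Sigma=-i\sigma$.

Let $\mathbb Z^\infty=\bigcup_K\mathbb Z^K$. Given baths $(D_x)_{x\in\mathbb Z^\infty}$, let $\sigma$ act on $\ell^2(\mathbb Z^K;\mathbb C^N)$ as multiplication by $\sigma_x$, and put
$$\mathcal G^K(p)=(p+\sigma(p)-h_KJ)^{-1}.$$
Call $(D_x)$ a *DMFT solution* if
$$\lim_{K\to\infty}\mathcal G^K_{xx}(p)=\hat g_x(p)\qquad\text{for all }x\text{ and }\operatorname{Re}p>0.\tag{1}$$
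Dependence on $x$ allows for ordered phases, such as antiferromagnets. If $D_x=D$ for all $x$, the central limit theorem turns (1) into the standard equation
$$\hat g(p)=\int(p+\sigma(p)-\epsilon J)^{-1}\varrho(d\epsilon),\tag{2}$$
where $\varrho$ is the standard Gaussian measure.

### Equilibrium

Let $\omega_d$ be even KMS states on $\mathbb Z^d$ that are invariant under translations and coordinate permutations. Limits of Gibbs states on tori are examples. Put
$$G^d_y(p)=\int_0^\infty e^{-pt}\,\omega_d(\{\gamma_y(t),\gamma_0\})\,dt.$$

**Theorem 1.** Let $V$ and $\beta$ be arbitrary. Every sequence $d\to\infty$ has a subsequence, and a random field of baths $(D_x)$, with the following properties.

(a) The field is almost surely a DMFT solution. Its law is invariant under translations and finite coordinate permutations.

(b) For distinct $x_1,\dots,x_k$ and any polynomials $P_j$ in the fields $\gamma^a(t)$, $t\in\mathbb R$,
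$$\omega_d\big(P_1(\gamma_{x_1})\cdots P_k(\gamma_{x_k})\big)\longrightarrow\mathbb E\prod_j\varphi_{D_{x_j}}(P_j).$$

(c) The lattice Green function is given by the local self-energy: for $\operatorname{Re}p>0$,
$$\sum_{y\in\mathbb Z^d}\big\|G^d_y(p)-\mathbb E\,\mathcal G^d_{y0}(p)\big\|^2\longrightarrow0.$$

**Theorem 2.** There is exactly one DMFT solution in each of these cases:

(i) $\beta\le\beta_0(N)$, with $V$ arbitrary;

(ii) $V=V_0+V_1$ with $V_0$ quadratic and $\|V_1\|\le v_0(N,\beta,V_0)$, with $\beta$ arbitrary.

Here $\beta_0,v_0>0$. The solution is independent of $x$ and solves (2), and the limits in Theorem 1 hold along the full sequence. In particular, with $\epsilon_d(k)=\sqrt{2/d}\sum_i\cos k_i$,
$$\int\Big\|\sum_ye^{-ik\cdot y}G^d_y(p)-\big(p+\sigma(p)-\epsilon_d(k)J\big)^{-1}\Big\|^2\frac{d^dk}{(2\pi)^d}\longrightarrow0.$$

### Real-time dynamics

Now let $J(t)$ and $V(t)$ be piecewise continuous. Take the initial state $\bigotimes_x\rho$, where $\rho$ is any even one-site state. The Néel state of the Hubbard model is covered by flipping the spins on one sublattice, which only changes $J$.

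A bath is now a measurable, locally bounded, positive-definite kernel $\Lambda^{ab}(t,s)=\langle\xi^a(t)\xi^b(s)\rangle$. The impurity starts in $\rho$ and evolves under $V(t)+i\gamma\cdot\xi(t)$. Its correlations are defined by the Dyson series and Wick's rule for $\xi$. Let $\chi^{ab}(t,s)=\langle\gamma^a(t)\gamma^b(s)\rangle$.

To $\Lambda$, and likewise to $\chi$, associate the Keldysh integral operator with kernel
$$\boldsymbol\Lambda(t,s)=\begin{pmatrix}1_{t>s}\,2\operatorname{Re}\Lambda(t,s)&\Lambda(t,s)\\0&-1_{t<s}\,2\operatorname{Re}\Lambda(t,s)\end{pmatrix},$$
where real parts are taken entrywise. Let $\kappa_{2k}$ count the pairings of $\{1,\dots,2k\}$ in which no proper nonempty interval is a union of pairs. The nonequilibrium DMFT equation is
$$\boldsymbol\Lambda=-\sum_{k\ge1}\kappa_{2k}\,J(\boldsymbol\chi J)^{2k-1}.\tag{3}$$
On $[0,T]$ the kernel of $(\boldsymbol\chi J)^n$ is bounded by $C^n/(n-1)!$, so the series converges.

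The $\kappa_{2k}$ are the free cumulants of $\varrho$ [18]. This means that $\int(1+\sum_k\kappa_{2k}X^{2k}-\epsilon X)^{-1}\varrho(d\epsilon)=1$ as power series. Taking $X=\boldsymbol\chi J$ turns (3) into the familiar analogue of (2),
$$\boldsymbol\chi=\int\big(1-\boldsymbol\chi(\boldsymbol\Lambda+\epsilon J)\big)^{-1}\boldsymbol\chi\,\varrho(d\epsilon).$$

**Theorem 3.** Equation (3) has exactly one solution on $[0,\infty)$. As $d\to\infty$, all multi-time correlations factorize over distinct sites and converge to those of the corresponding impurity.

## 3. Overlapping loops

In this section $J$ and $V$ may depend on time, and all times lie in $[-T,T]$. Constants depend only on $N$, $T$ and $\sup\|V\|$. No state is involved.

The symbol $\mathcal E$ denotes a kernel $Ce^{Ch}$, where $C$ may change at each occurrence. Thus $h\mathcal E\le\mathcal E$ and $\mathcal E\mathcal E\le\mathcal E$ entrywise.

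We have $e^{sh}(x,y)=\prod_iI_{x_i-y_i}(s\sqrt{2/d})$. The Bessel functions satisfy $I_0(u)\le e^{u^2/4}$, and $I_n(u)\le\frac u2I_0(u)$ for $n\neq0$. Hence
$$\mathcal E(x,x)\le C,\qquad\sum_y\mathcal E(x,y)^2\le C,\qquad\mathcal E(x,y)\le Cd^{-1/2}\quad(x\ne y).\tag{4}$$
This gives our triple contraction estimate:
$$\sum_{z\ne y}\mathcal E(y,z)^2\,\mathcal E(z,w)\le d^{-1/2}\mathcal E(y,w).\tag{5}$$

For a finite set $S$, let $\alpha^S_t$ be the dynamics with all bonds touching $S$ deleted. Put $\gamma^S_x(t)=\alpha_t^S(\gamma_x)$. For $y\in S$, define the cavity field
$$\zeta^S_y(t)=\sum_{u\notin S}h_{yu}\gamma^S_u(t),\qquad\zeta_y=\zeta_y^{\{y\}}.$$
If $y\notin S$ and $S'=S\cup\{y\}$, then
$$\alpha^S_t=\operatorname{Ad}\Gamma(t)\circ\alpha^{S'}_t,\qquad\dot\Gamma(t)=-\Gamma(t)\,\gamma_y^{S'}(t)\cdot J(t)\zeta_y^{S'}(t),\qquad\Gamma(0)=1.\tag{6}$$
When $S=\emptyset$, call this unitary $\Gamma_y$.

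Odd self-adjoint operators $O_u$ at distinct sites anticommute, so $\|\sum c_uO_u\|\le\|c\|_2\sup\|O_u\|$ for real $c$. Apply this with $c=h(x,\cdot)$ and $c=h^2(x,\cdot)$, using the equation of motion $\dot\gamma=hJ\gamma+F$. It follows that $\gamma_x(t)$, $\alpha_t(\zeta_x(0))$, $\Gamma_x(t)$ and hence $\zeta_x(t)$ are bounded and Lipschitz in $t$, uniformly in $d$.

**Lemma 4.** Componentwise, and uniformly in $S$,
$$\|\{\gamma^S_u(t),\gamma^S_w(s)\}\|\le\mathcal E(u,w).\tag{7}$$
If $w\notin S$, then also
$$\big\|\big[\{\gamma^S_u(t),\gamma^S_w(s)\},\gamma^S_v(r)\big]\big\|\le\sum_{z\notin S}\mathcal E(u,z)\mathcal E(w,z)\mathcal E(v,z).\tag{8}$$

*Proof.* Let $f_u(t)$ be the largest component on the left of (7). The term $F$ in the equation of motion is a polynomial in the fields at one site and time. The graded Leibniz rule therefore gives
$$f_u(t)\le\delta_{uw}+C\Big|\int_s^t\big((1+h)f\big)_u\Big|.$$
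Since $f\le1$ and $h$ has nonnegative entries, iteration proves (7).

Let $f'$ be defined like $f$, with $(v,r)$ in place of $(w,s)$. Let $q_u(t)$ be the largest component on the left of (8). Equal-time anticommutators are scalars, so $q_u(s)=0$. Using the Leibniz rule twice gives
$$q_u(t)\le C\Big|\int_s^t\Big(\big((1+h)q\big)_u+f_uf'_u\Big)\Big|.$$
For $z\in S$ we have $f_z=0$, because $z$ is decoupled from $w$. Iteration and (7) now prove (8). ∎

Combining (8) and (5), for $y\in S$ and $w\notin S$ we obtain
$$\big\|[\{\zeta^S_y(t),\gamma^S_w(s)\},\zeta^S_y(r)]\big\|\le d^{-1/2}\mathcal E(y,w).\tag{9}$$
In the same way, for all $x$ and $v$,
$$\begin{aligned}\big\|[\{\zeta_x(t),\zeta_x(s)\},\gamma_v^{\{x\}}(r)]\big\|&\le d^{-1/2}\mathcal E(x,v),\\ \big\|[\{\zeta_x(t),\zeta_x(s)\},\zeta_x(r)]\big\|&\le Cd^{-1/2}.\end{aligned}\tag{10}$$

Next we identify the unimproved terms. Let $R_x(t,s)=\{\gamma_x(t),\gamma_x(s)\}$, a matrix of operators with norm at most $N$. For a walk $\pi=(x_0,\dots,x_n)$, put $h_\pi=(2d)^{-n/2}$ and
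$$R_\pi(t)=\int_{t>s_1>\dots>s_n>0}R_{x_0}(t,s_1)J(s_1)R_{x_1}(s_1,s_2)\cdots J(s_n)R_{x_n}(s_n,0)\,ds.$$
Then $\|R_\pi(t)\|\le N(NT)^n/n!$. Any sum over walks with weights $h_\pi$ and such a factorial bound is at most $\mathcal E$. Its tail beyond length $n_0$ is at most $2^{-n_0}\mathcal E$. By (4), we may therefore take limits separately for each length, both on the diagonal and in $\ell^2$.

**Proposition 5.** For $y,w\notin S$ and $0\le t\le T$,
$$\Big\|\{\gamma^S_y(t),\gamma_w\}-\sum_\pi h_\pi R_\pi(t)\Big\|\le(1+|S|)\,d^{-1/2}\mathcal E(y,w),$$
where $\pi$ runs over the self-avoiding walks from $y$ to $w$ that avoid $S$.

*Proof.* By (6), (7) and (4), decoupling one further site other than $u$ changes $\gamma^S_u(t)$ by at most $Cd^{-1/2}$. Hence
$$\|\gamma^S_u(t)-\gamma_u(t)\|\le C|S|d^{-1/2}\qquad(u\notin S).\tag{11}$$
This settles the case $y=w$.

Let $y\ne w$, and take $S'$ and $\Gamma$ from (6). Put
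$$B=\gamma_w^b,\qquad Y(s)=J(s)\{\zeta_y^{S'}(s),B\},\qquad\varepsilon=d^{-1/2}\mathcal E(y,w).$$
The entries of $Y(s)$ are even and supported away from $y$, so they commute with $\gamma_y^{S'}(r)$. By (9) and (6) they commute with $\Gamma(r)$, and hence with $\gamma_y^S(r)$, up to $O(\varepsilon)$. Therefore
$$\frac d{ds}\,\Gamma(s)B\,\Gamma(s)^*=-\Gamma(s)\,\gamma_y^{S'}(s)\cdot Y(s)\,\Gamma(s)^*=-\gamma_y^S(s)\cdot Y(s)+O(\varepsilon).$$
Also, $\gamma_y^S(t)$ anticommutes with $\Gamma(t)B\,\Gamma(t)^*$, because $\gamma_y^{S'}(t)$ anticommutes with $B$. Integrate over $s$, take the anticommutator with $\gamma_y^S(t)$, and use (11) and (7). The result is
$$\{\gamma^S_y(t),\gamma_w\}=\sum_{u\notin S'}h_{yu}\int_0^tR_y(t,s)J(s)\{\gamma^{S'}_u(s),\gamma_w\}\,ds+O\big((1+|S|)\varepsilon\big).$$

Fix the kernel $\mathcal E$ in this identity and iterate, stopping each walk when it reaches $w$. The unexpanded remainder after $n$ steps is at most $(NT)^n(h^n\mathcal E)(y,w)/n!$, which tends to zero. The errors sum to at most
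$$d^{-1/2}\sum_{n\ge0}(1+|S|+n)\frac{(NT)^n}{n!}(h^n\mathcal E)(y,w),$$
which has the required form. ∎

A *loop at $x$* is a self-avoiding walk $\lambda$ that avoids $x$ and has both ends adjacent to $x$. Length zero is allowed. Its weight is $h^\circ_\lambda=h_\lambda/(2d)$. Proposition 5 with $S=\{x\}$ gives
$$\{\zeta_x(t),\zeta_x(0)\}=\sum_{\lambda\text{ loop at }x}h_\lambda^\circ R_\lambda(t)+O(d^{-1/2}).\tag{12}$$

We also need a counting observation. A closed walk of $2k$ steps uses at most $k$ coordinates, and only $O_k(d^{k-1})$ such walks from $x$ use fewer. Let $X$ be a bounded function on the loops that close up to $2k$ steps. Then
$$\sum_\lambda h^\circ_\lambda X(\lambda)=\operatorname*{Avg}_{i}\Phi(i)+O_k(1/d).\tag{13}$$
Here $i$ ranges over $k$-tuples of distinct coordinates. The quantity $\Phi(i)$ is $2^{-k}\sum X(\lambda)$, summed over the loops whose coordinates, in order of first use, are $i$. The same statement holds for unrestricted closed walks.

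A loop with a given $i$ is specified by $k$ signs and a pairing of its steps. Self-avoidance says that no proper interval is a union of pairs. So $\Phi=\kappa_{2k}$ when $X=1$.

## 4. The impurity self-energy

Write $(f*g)(t)=\int_0^tf(t-s)g(s)\,ds$.

**Lemma 6.** For every equilibrium bath there are a real antisymmetric matrix $A$ and a real continuous positive-definite function $m$, both bounded in terms of $N$ and $\|V\|$, such that
$$\dot g=-Ag-(D+m)*g,\qquad\varphi_D(\{F(t),\gamma\})=-Ag-m*g.\tag{14}$$
Moreover $g(0)=1$, $\|g(t)\|\le1$ and $\sigma=A+\hat m$.

*Proof.* We use the Mori–Zwanzig projection. Complete the odd self-adjoint operators in the real inner product $(X,Y)=\varphi_D(\{X,Y\})$. The dynamics is an orthogonal group $e^{tL}$. The $\gamma^a$ are orthonormal, so $\|g\|\le1$, and they satisfy $L\gamma=\xi(0)+F$.

Let $\Pi$ project onto their orthogonal complement. Then $L'=\Pi L\Pi$ is skew-adjoint, as it differs from $L$ by a bounded antisymmetric operator of finite rank. The commutator of $V+i\gamma\cdot\xi(0)$ with a bath field is a linear combination of the $\gamma^a$. Hence $e^{tL'}\xi(s)=\xi(s+t)$. Also $F$ is orthogonal to every $\xi(s)$, since they anticommute.

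For $X=\Pi X$, Duhamel's formula gives
$$(e^{tL}X,\gamma^b)=-\int_0^t\sum_c\big(e^{sL'}X,\ \xi^c(0)+\Pi F^c\big)\,g^{cb}(t-s)\,ds.$$
Apply this to $X=\xi^a(0)$ and to $X=\Pi F^a$. We obtain (14) with $A^{ab}=-(L\gamma^a,\gamma^b)$ and $m^{ab}(t)=(e^{tL'}\Pi F^a,\Pi F^b)$. ∎

## 5. Proof of Theorem 1

**Step 1: the limit algebra.** Work in the C\*-algebra of bounded sequences of observables, indexed by $d$, modulo sequences tending to zero in norm. Put $\xi_x(t)=J\zeta_x(t)$. Let $\mathfrak B_x$ be generated by $\gamma_x$ and all $\xi_x(t)$, and let $\mathfrak B$ be generated by all the $\mathfrak B_x$.

By (6), $\mathfrak B_x$ contains $\Gamma_x(t)$ and is $\alpha$-invariant. Since $\dot\Gamma_x=-\alpha_t(\gamma_x\cdot\xi_x(0))\Gamma_x$, it is equally generated by the $\alpha_t(\gamma_x)$ and $\alpha_t(\xi_x(0))$. Hence, by (7) and (4), different algebras $\mathfrak B_x$ commute in the graded sense.

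The Lipschitz bounds of §3 show that $\mathfrak B$ is separable and that $\alpha$ is strongly continuous on it. Pass to a subsequence along which $\omega_d$ converges on $\mathfrak B$ to a state $\omega$. The KMS condition, in its form integrated against test functions, passes to the limit.

The entries of $Z_x(t,s)=\{\xi_x(t),\xi_x(s)\}$ are even. They commute with $\gamma_x$, and by (10) with every $\xi_x(r)$. So they are central in $\mathfrak B$. By (6) it follows that $\alpha_r(Z_x(t,s))=Z_x(t+r,s+r)$.

**Step 2: the impurities.** Decompose $\omega$ by F4. Replace each factor state by its average $\varphi$ with its image under parity. Since $\omega$ is even, $\omega=\mathbb E\varphi$. By uniqueness in F4, the law of $\varphi$ is invariant under the lattice symmetries.

Each $\varphi$ is an even KMS state. In its GNS representation, the even central elements $Z_x(t,s)$ are scalars. By Step 1 they have the form $D_x(t-s)$, and $D_x$ is a bath.

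For any finite set of sites, the operators $\gamma_x$ and $\xi_x(t)$ thus represent the graded tensor product of the impurity algebras of the $D_x$. By (6) this representation intertwines the dynamics. By F1 and F2 that tensor product has only one even KMS state, namely $\bigotimes_x\varphi_{D_x}$. This proves (b).

In particular, for every self-avoiding walk $\pi$,
$$\varphi(R_\pi(t))=g_\pi(t),\qquad\text{where }g_\pi=g_{x_0}J*g_{x_1}J*\dots*g_{x_n}.\tag{15}$$

**Step 3: the loop equation.** For $x\in\mathbb Z^K$, define
$$D_x^K=-\sum_\lambda h^\circ_\lambda\,Jg_\lambda J,$$
summed over the loops at $x$ in $\mathbb Z^K$, with the weights of dimension $K$. We claim that
$$\varepsilon_K:=\int_0^T\big(\mathbb E\|D_x(t)-D^K_x(t)\|^2\big)^{1/2}dt\longrightarrow0.\tag{16}$$
By translation invariance $\varepsilon_K$ does not depend on $x$, so take $x=0$.

Fix $k$, and let $X(\lambda)$ be one entry of $R_\lambda(t)$, computed in dimension $d$. For $K\le d$, let $S_K$ be the average of $\Phi(i)$ in (13) over tuples from $\{1,\dots,K\}$.

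By permutation invariance, $\omega_d(\Phi(i)^*\Phi(j))$ has the same value for all disjoint $i,j$. In each of the four terms of $(S_d-S_K)^*(S_d-S_K)$, the proportion of pairs that are not disjoint is $O_k(1/K)$. Hence
$$\omega_d\big((S_d-S_K)^*(S_d-S_K)\big)=O_k(1/K).$$
Use (12), let $d\to\infty$, and sum over $k$. As $J^T=-J$, this shows that the entries of
$$Z_0(t,0)+\sum_{\lambda\subset\mathbb Z^K}h^\circ_\lambda\,JR_\lambda(t)J$$
tend to zero in $L^2(\omega)$ as $K\to\infty$. Now (16) follows from (15), the inequality $\mathbb E|\varphi(X)|^2\le\omega(X^*X)$, and dominated convergence.

**Step 4: the lattice Dyson equation.** In this step $h$, $\mathcal E$ and all walks refer to $\mathbb Z^K$. Let $v=v^K$ solve
$$\dot v=(hJ-A)v-m*v,\qquad v_y(0)=\delta_{y0},\tag{17}$$
where $A$ and $m$ act sitewise. Then $\hat v_y=\mathcal G^K_{y0}$. The operator $hJ-A$ is antisymmetric and $m$ is positive definite. Pairing (17) with $v$ and integrating therefore shows that each column of $v(t)$ has $\ell^2$ norm at most one.

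Define $u_y=\sum_\pi h_\pi g_\pi$, summed over the self-avoiding walks from $y$ to $0$. Then $u_0=g_0$. Let $u_w^{(y)}$ be the part of $u_w$ coming from walks that avoid $y$. By (14),
$$\dot u_y=-A_yu_y-(D_y+m_y)*u_y+\sum_wh_{yw}Ju_w^{(y)}.$$

A self-avoiding walk that starts at a neighbour of $y$ and visits $y$ splits uniquely into a loop at $y$ and a disjoint walk $\pi$ from $y$ to $0$. Let $D_y^{K,\pi}$ be the part of $D_y^K$ coming from loops disjoint from $\pi$. It follows that $u$ solves (17) with the additional source
$$e_y=\sum_{\pi:y\to0}h_\pi\,(D_y^{K,\pi}-D_y)*g_\pi.$$

The loops at $y$ through a given site $z\ne y$ contribute at most
$$\sum_{j,l\ge1}\frac{T^{j+l-2}}{(j+l-2)!}\,h^j(y,z)\,h^l(z,y)\le\mathcal E(y,z)^2\le\frac CK.$$
So $\|D_y^{K,\pi}-D_y^K\|\le Cn/K$ when $\pi$ has $n$ steps. Together with (16) and $\|g_\pi\|\le T^n/n!$, this gives
$$\big(\mathbb E\|e_y(t)\|^2\big)^{1/2}\le(\varepsilon_K+K^{-1})\,\mathcal E(y,0).$$
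Apply Gronwall's inequality in $\ell^2$. Its constant is independent of $K$, because $hJ-A$ generates isometries and $m$ is bounded. With (4) we get
$$\sup_{t\le T}\ \mathbb E\sum_y\|u^K_y(t)-v^K_y(t)\|^2\longrightarrow0.\tag{18}$$

**Step 5: proof of (a).** By (18), $v^K_0(t)\to g_0(t)$ in mean square. To obtain almost sure convergence, let $\ell_x$ solve $\dot\ell_x=-A_x\ell_x-m_x*\ell_x$ with $\ell_x(0)=1$. Then $\|\ell_x\|\le1$, and
$$v^K_0=\sum_\pi h_\pi\,\ell_{x_0}J*\dots*\ell_{x_n},$$
summed over all closed walks at $0$ in $\mathbb Z^K$.

By (13), the contribution of each length is, up to $O(1/K)$, the average of one bounded random variable over the permutations of $K$ coordinates. These averages form a reverse martingale, so they converge almost surely. Thus $v_0^K(t)\to g_0(t)$ almost surely for each $t$.

Fubini's theorem and dominated convergence now give (1) at $x=0$, simultaneously for all $p$. Translation invariance gives it at every $x$.

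**Step 6: proof of (c).** By Proposition 5 and (4),
$$\omega_d(\{\gamma_y(t),\gamma_0\})=\sum_{\pi:y\to0}h_\pi\,\omega_d(R_\pi(t))$$
up to an error $O(d^{-1/2})$ in $\ell^2$.

Every $n$-step walk ending at $0$ is a coordinate permutation of one of finitely many walks in $\mathbb Z^n$. Hence, by (15), $\omega_d(R_\pi(t))-\mathbb Eg_\pi(t)\to0$ uniformly over self-avoiding walks of each fixed length. The sum above therefore differs from $\mathbb Eu^d_y(t)$ by $o(1)$ in $\ell^2$. By (18) the same holds with $\mathbb Ev^d_y(t)$.

Both sides are bounded in $\ell^2$ uniformly in $t$, the left side by Bessel's inequality. Taking Laplace transforms proves (c). ∎

## 6. Proof of Theorem 2

In this section $p$ ranges over the Matsubara frequencies $(2n+1)\pi/\beta$, $n\ge0$. For two baths $D,D'$, the symbol $\delta$ denotes the difference of corresponding quantities.

**Lemma 7.** Let $\eta=\sup_pp\|\delta\hat D(p)\|$. For an odd one-site operator $O$, put $f(t)=\varphi_D(\{O(t),\gamma^b\})$. Then
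$$p\,|\delta\hat f(p)|\le C_N\beta^2\|O\|\,\eta,$$
uniformly in $V$. If $\eta=0$, then $D=D'$.

*Proof.* Write $O[s]=O(-is)$ inside correlation functions. The spectral theorem and the KMS condition give
$$\hat f(p)=-i\int_0^\beta e^{ips}\,\varphi_D(O[s]\gamma^b)\,ds.\tag{19}$$

Interpolate by the baths $D_\theta=(1-\theta)D+\theta D'$. Let $\Lambda_\theta(s)$ be the antiperiodic imaginary-time covariance of the uncoupled bath. As in (19), its Fourier coefficients at $\pm p$ are $i\hat D_\theta(p)$ and the adjoint of that matrix. Parseval's identity gives
$$\int_0^\beta\|\Lambda_1-\Lambda_0\|\,ds\le C_N\beta\eta.$$
If $\eta=0$, analytic continuation gives $D=D'$.

Expand in the coupling by F2, and apply Wick's rule to the bath. For a product $X$ of one-site operators at imaginary times, this gives
$$\langle\mathsf TX\rangle_\theta=\frac{\langle\mathsf TXe^{S_\theta}\rangle_V}{\langle\mathsf Te^{S_\theta}\rangle_V},\qquad S_\theta=\frac12\iint_{[0,\beta]^2}\gamma[r]\cdot\Lambda_\theta(r-r')\gamma[r']\,dr\,dr'.$$
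Here $\mathsf T$ is time ordering and $\langle\cdot\rangle_V$ is the Gibbs state of the isolated site. The series converge absolutely by F3, and the denominator is positive.

Thus $\partial_\theta\langle\mathsf TO[s]\gamma^b\rangle_\theta$ is the truncated correlation of $O[s]\gamma^b$ with $S_1-S_0$. Fix $r$ and $r'$. They cut $[0,\beta]$ into three intervals. On each, by F3, the truncated correlation with $\gamma[r]\gamma[r']$ extends analytically in $s$ to a vertical strip, where it is bounded by $2\|O\|$.

Move the contour in (19) upward, where $e^{ips}$ decays. Each interval then contributes at most $4\|O\|/p$. Integrating over $r$, $r'$ and $\theta$ finishes the proof. ∎

Take two DMFT solutions, and now let $\eta=\sup_{x,p}p\|\delta\hat D_x(p)\|$, which is at most $2$. Fix $x$. Let $M$ be the restriction of $p+\sigma-hJ$ to $\mathbb Z^K\setminus\{x\}$, and let $b_y=h_{yx}J$. Then $\|M^{-1}\|\le1/p$ and $\|b\|\le1$. The Schur complement formula turns (1) into
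$$\hat D_x=\lim_{K\to\infty}b^*M^{-1}b.\tag{20}$$

**Case (i).** Take $\beta\le1$, so that $p\ge\pi$. We have
$$\hat\ell=(p+\sigma)^{-1}=(1-\hat g\hat D)^{-1}\hat g,\qquad\|\hat g\|,\|\hat D\|\le1/p.$$
Lemma 7 therefore gives
$$\|\delta\hat\ell\|\le C\big(\|\delta\hat g\|+p^{-2}\|\delta\hat D\|\big)\le C_N\beta^2\eta/p.$$
With $h$ restricted as in $M$, the resolvent identity reads
$$M^{-1}-M'^{-1}=(1+M^{-1}hJ)\,\delta\hat\ell\,(1+hJM'^{-1}).\tag{21}$$

We bound the outer factors by a Combes–Thomas argument. Let $q(y)=(1+|y-x|_1)^{1/2}$. A site at distance $n$ from $x$ has at most $2K$ outward neighbours. A site at distance $n+1$ has at most $n+1$ inward neighbours. By the Schur test, the block of $h$ between these two shells has norm at most $\sqrt{n+1}$. Hence
$$\|hq^{-1}\|\le2,\qquad\|qhq^{-1}-h\|\le1.$$
So $qM'q^{-1}$ has Hermitian part at least $p-1$. Since $qb=\sqrt2\,b$, we get
$$\|hJM'^{-1}b\|\le\frac{2\sqrt2}{p-1}.$$
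The same bound holds with $M^*$ in place of $M'$. Now (20) and (21) give $\eta\le C_N\beta^2\eta$. Thus $\eta=0$ for small $\beta$.

**Case (ii).** Take $\|V_1\|\le1$, and let constants depend on $N$, $\beta$ and $V_0$. Write $F=-A_0\gamma+F_1$ with $F_1=i[V_1,\gamma]$, and let $f(t)=\varphi_D(\{F_1(t),\gamma\})$. By (14),
$$(\sigma-A_0)\hat g=-\hat f.$$
Since $\|\hat g^{-1}\|\le Cp$, we have $\|\sigma-A_0\|\le C\|V_1\|$. Lemma 7 then gives
$$\|\delta\sigma\|=\big\|\big(\delta\hat f+(\sigma'-A_0)\,\delta\hat g\big)\hat g^{-1}\big\|\le C\|V_1\|\eta.$$
By (20), $\|\delta\hat D_x\|\le p^{-2}\sup_y\|\delta\sigma_y\|$. Thus $\eta\le C\|V_1\|\eta$, and $\eta=0$ for small $V_1$.

In both cases a solution exists by Theorem 1. Its translates are also solutions, so it is independent of $x$. All subsequential limits therefore agree. The momentum-space statement is Theorem 1(c) combined with Plancherel's identity. ∎

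## 7. Proof of Theorem 3

**Step 1: factorization.** By adding $N$ inert components at each site, we may assume that $\rho$ is a pure even state. Let $P_x$ be its projection at site $x$. Let $\omega$ be the product state and $\Omega$ its GNS vector. Put $\mathcal N=\sum_x(1-P_x)$ and $\nu_r=\operatorname{Ad}e^{ir\mathcal N}$.

Order the sites. The identity $1-|\Omega\rangle\langle\Omega|=\sum_v(1-P_v)\prod_{u<v}P_u$ gives the Efron–Stein bound
$$|\omega(XY)-\omega(X)\omega(Y)|\le\sum_v\|[P_v,X]\|\,\|[P_v,Y]\|.\tag{22}$$
Suppose $X$ is a fixed polynomial in the fields $\nu_r(\gamma_x(t))$. Since $\nu_r$ fixes $P_v$, (7) gives $\|[P_v,X]\|\le\mathcal E(x,v)$. By (22) and (4), expectations of such polynomials factorize over distinct sites, up to $O(d^{-1/2})$.

**Step 2: the bath is Gaussian.** We can run the dynamics forward and backward, and insert evolutions under the on-site Hamiltonian $\mathcal N$. In this way any fixed number of automorphisms $\nu_r\alpha_t$, with $r\in[0,2\pi]$ and $t\le T$, occur along a single evolution of the type allowed in §3. The same is true for the cavity dynamics.

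Hence (10) applies to $Z=\{\nu_r\zeta_x(t),\zeta_x(s)\}$. Its entries commute with all $\zeta_x(s')$ up to $O(d^{-1/2})$. By (10), (22) and (4), their variances are $O(1/d)$.

Let $X$ be $\gamma^a_x(t)$ or $\zeta^a_x(t)$. Then $X\Omega\perp\Omega$, and
$$\langle X\Omega,\mathcal NX\Omega\rangle\le\sum_v\|[P_v,X]\|^2\le C.$$
Put
$$k_L(r)=\frac1{2\pi}\sum_{j=1}^Le^{ijr},\qquad X^-=\int_0^{2\pi}k_L(r)\,\nu_r(X)\,dr.$$
Then $X^-\Omega=0$ and $(X^-)^*\Omega=1_{[1,L]}(\mathcal N)X\Omega$. So for any $Y$, uniformly in $d$,
$$\omega(XY)=\int_0^{2\pi}k_L(r)\,\omega(\{\nu_rX,Y\})\,dr+O(L^{-1/2}\|Y\|).\tag{23}$$

Let $X$ be a cavity field at $x$, and let $Y$ be a product of an odd number of such fields. Expand the anticommutator by the Leibniz rule. Each resulting entry of $Z$ can be moved to the right and replaced by its mean, at a cost $O(d^{-1/2})$. Let $d\to\infty$ and then $L\to\infty$, using (23) once more for each pair. This gives Wick's recursion.

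By equicontinuity, the covariances of $\gamma_x(t)$ and of $J(t)\zeta_x(t)$ converge locally uniformly along a subsequence. Call the limits $\chi$ and $\Lambda$. The cavity fields are supported away from $x$, so $\omega$ factorizes exactly between them and site $x$. The Dyson series (6) converges uniformly in $d$. Hence all one-site correlations converge to those of the impurity with bath $\Lambda$.

**Step 3: self-consistency.** Apply (12) to the following evolution:

1. Run backward from time $s$ to time $0$.
2. Evolve under $\mathcal N$ for time $r$.
3. Run forward from time $0$ to time $t$.

The final automorphism is $\alpha_s^{-1}\nu_r\alpha_t$. Apply $\alpha_s$ to both sides of (12). The left side becomes $\Gamma_x(s)Z\,\Gamma_x(s)^*$, which equals $Z+O(d^{-1/2})$ by Step 2.

Take expectations. By Step 1 each loop factorizes. By (13), the loops with $2k-1$ sites have total weight $\kappa_{2k}+o(1)$.

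There is no hopping during the middle stage. So exactly one factor of each loop straddles that stage, and it equals $a_r(t',s')=\omega(\{\nu_r\gamma_0(t'),\gamma_0(s')\})$. The factors in the last stage give the kernel $a^R=1_{t'>s'}\,a_0$. The factors in the first stage, where the hopping matrix is $-J$, give $a^A=-1_{t'<s'}\,a_0$. Thus, uniformly in $r$,
$$\omega(Z)=\sum_{k\ge1}\kappa_{2k}\sum_{j=0}^{2k-2}\big[(a^RJ)^j\,a_r\,(Ja^A)^{2k-2-j}\big](t,s)+o(1).$$

Integrate against $k_L$ and use (23) on both sides. Let $d\to\infty$, then $L\to\infty$, and multiply by $J(t)$ on the left and $J(s)^T$ on the right. This is the upper right block of (3).

The diagonal blocks follow from (12), (13) and Step 1, applied to the evolution that runs directly from $s$ to $t$, forward or backward.

**Step 4: uniqueness.** Take two solutions, and let $\eta(\tau)=\sup_{t,s\le\tau}\|\delta\Lambda(t,s)\|$ for $\tau\le T$.

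The term of the Dyson series for $\chi$ with $2n$ bath fields has $(2n-1)!!$ pairings and a time-ordering factor at most $C^n/(2n)!$. Replace one covariance at a time and sum over $n$. This gives
$$\sup_{t,s\le\tau}\|\delta\chi(t,s)\|\le C\iint_{[0,\tau]^2}\|\delta\Lambda\|\le C'\int_0^\tau\eta.$$
By the factorial bound stated after (3), the right side of (3) is Lipschitz in $\chi$ for the supremum norm on $[0,\tau]^2$. Hence $\eta(\tau)\le C\int_0^\tau\eta$, and so $\eta=0$. All subsequential limits therefore coincide, and the full sequence converges. ∎
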